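# The volume conjecture and quantum modularity for all hyperbolic two-bridge knots

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Kashaev's volume conjecture for every hyperbolic two-bridge link. For every hyperbolic two-bridge knot we prove the stronger quantum modularity conjecture of Zagier, to all orders and at every rational point.

## 1. Introduction

Write $e(x)=e^{2\pi ix}$. Let $J_N(K;q)$ be the $N$-th colored Jones polynomial, normalized to be $1$ for the unknot, and put
$$\mathbf J_K(x)=J_{\operatorname{den}(x)}(K;e(-x))\qquad(x\in\mathbb Q).$$
Then $\langle K\rangle_N=\mathbf J_K(-1/N)$ is the Kashaev invariant [MM]. For hyperbolic $K$, the volume conjecture [K] predicts that $\frac{2\pi}{N}\log|\langle K\rangle_N|\to\operatorname{Vol}(K)$. Zagier's quantum modularity conjecture [Z, GZ] refines this to an asymptotic transformation law for $\mathbf J_K$ under $SL_2(\mathbb Z)$.

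**Previous results.** Among hyperbolic knots, the volume conjecture is known for those with at most seven crossings (Ekholm, Andersen–Hansen, Ohtsuki, Ohtsuki–Yokota; see [O, BD]). Chen and Zhu [CZ] proved it for the twist knots $K_p$ with $p\ge6$. A preprint of J. Murakami [M] treats double twist knots, with $N$ odd. Quantum modularity is known for $4_1$ [GZ] and, by Bettin and Drappeau [BD], for the hyperbolic knots other than $7_2$ with at most seven crossings. To my knowledge it was not known for any infinite family of hyperbolic knots. For general two-bridge knots, Ohtsuki and Takata [OT] identified the *predicted* leading coefficient in terms of Reidemeister torsion.

**Theorem 1.** *Let $K$ be a hyperbolic two-bridge knot with invariant trace field $\mathbb F$. There are a number $\mathsf v$ with*
$$2\pi\mathsf v\equiv\operatorname{Vol}(K)+i\operatorname{CS}(K)\pmod{i\pi^2\mathbb Z}$$
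*and series $\Phi_{a/c}\in\mathbb C[[\hbar]]$ with the following property. Let $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in SL_2(\mathbb Z)$ with $c>0$. As $x\to+\infty$ through rationals of bounded denominator,*
$$\mathbf J_K(\gamma x)=(cx+d)^{3/2}e^{\mathsf v(x+d/c)}\big(\mathbf J_K(x)\Phi_{a/c}(\hbar)+O(\hbar^\infty)\big),\qquad \hbar=\frac{2\pi i}{c(cx+d)}.$$
*Moreover $\Phi_{a/c}^{\,8c}\in\mathbb F(e(1/c))[[\hbar]]$, and $\Phi_0(0)\ne0$.*

This is Zagier's conjecture in the form stated in [BD], including its arithmetic part. That form does not assert nonvanishing of $\Phi_{a/c}$ for $c>1$, and we do not prove it.

**Theorem 2.** *The volume conjecture holds for every hyperbolic two-bridge knot or link. For knots, $\langle K\rangle_N\sim N^{3/2}e^{N\mathsf v}\Phi_0(2\pi i/N)$ to all orders.*

Lovejoy and Osburn [LO] asked whether their generalized Kontsevich–Zagier series $F_{m,p}$ and $\mathcal F_{m,p}$ are quantum modular. These series are Kashaev invariants of double twist knots. Theorem 1 therefore answers the question for all of them except $F_{1,1}$, which is Zagier's original example.

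**Method.** We write the invariant as a contour integral and lower the contour by Morse theory. Section 3 shows that every critical point other than the geometric one has smaller volume, including degenerate critical points and those at infinity. Section 5 deforms the contour without leaving the region where the exact integrand is controlled. An intersection number then shows that the geometric saddle contributes exactly once. No numerical estimates are used.

## 2. A state sum

Let $\varepsilon=(\varepsilon_0,\dots,\varepsilon_n)\in\{\pm1\}^{n+1}$. Build an alternating rational tangle from the word
$$\varepsilon_0,\varepsilon_0,\varepsilon_1,\dots,\varepsilon_{n-1},\varepsilon_n,\varepsilon_n,$$
where $+$ twists the two right ends and $-$ twists the two lower ends. Choose the initial trivial tangle and the closure so that the diagram is reduced, and call the link $K_\varepsilon$. The hyperbolic two-bridge links are exactly the $K_\varepsilon$ with $\varepsilon$ nonconstant (see [GF, Appendix]). Fix such a link $K=K_\varepsilon$.

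Call $j\in\{1,\dots,n\}$ a *valley* if $(\varepsilon_{j-1},\varepsilon_j)=(-,+)$ and a *peak* if this pair is $(+,-)$. Valleys and peaks are *hinges*. Let $\mathsf h\ge1$ be their number.

Let $q$ be a primitive $M$-th root of unity. Put
$$k^*=M-1-k,\qquad g(k)=(-1)^kq^{k(k+1)/2},\qquad f(k)=1/(q;q)_k,$$
with $f(k)=0$ for $k<0$. Define $T(k_1,\dots,k_n)$ as the product of the following factors:

- for $1\le j\le n$: $g(k_j)f(k_j)^2$ at a valley, $g(k_j)f(k_j^*)^2$ at a peak, and $g(k_j)^{\varepsilon_j}$ otherwise;
- for $1\le t<n$: $f(k_{t+1}-k_t)$ if $\varepsilon_t=+$, and $(gf)(k_t-k_{t+1})$ if $\varepsilon_t=-$.

**Lemma 3.** *If $K$ is a knot, there is an integer $\nu$, independent of $M$ and $q$, such that*
$$J_M(K;q)=q^\nu M^{\mathsf h+1}\sum_{0\le k_1,\dots,k_n<M}T(k).\tag{1}$$
*For links, the same holds with $q^\nu$ replaced by a root of unity.*

*Proof.* Use the Kauffman bracket with $q=\mathsf A^4$; the other convention mirrors $K$. Put $m=M-1$. Let $\mathsf e_k$ be the crossingless diagram joining four $m$-strand Jones–Wenzl projectors, with $k$ arcs along each vertical side and $m-k$ along each horizontal side.

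Twist the right ends of $\mathsf e_k$. Absorb the $k$ returning arcs into the projectors, and expand the remaining crossing of two cables of width $w=m-k$ by Yamada's formula (see [H]). The result is
$$(-1)^k\mathsf A^{-k(k+2)-2kw}\sum_j\mathsf A^{w^2+2j^2-4jw}\binom wj_q\mathsf e_{k+j}.$$
At our root of unity, $\binom wj_q=(-1)^jq^{-kj-j(j+1)/2}\binom{k+j}{j}_q$. Reflection in a diagonal gives the other twist. Hence the coefficient of $\mathsf e_l$ in the $\pm$ twist of $\mathsf e_k$ is $\mathsf A^{\pm m^2}(-\mathsf A^2)^{l-k}P_\pm(l,k)$, where
$$P_+(l,k)=\binom lk_qg(k)=M\bar f(l^*)f(l-k)\bar f(k),\qquad P_-(l,k)=\overline{P_+(l^*,k^*)}.$$
Here we used
$$\bar f=gf,\qquad Mf(k)\bar f(k^*)=1,\qquad g(k^*)=g(k).\tag{2}$$

The two closures of $\mathsf e_l$, divided by the colored unknot, are $\pm[M]/[l+1]$ and $\pm[M]/[M-l]$ in terms of quantum integers. They specialize to $\delta_{l,m}$ and $\delta_{l,0}$. So, up to a phase, $J_M$ is a corner entry of a product of matrices $P_\pm$. The $q$-binomial theorem gives
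$$P_+^2(l,0)=M\bar f(l^*),\qquad P_+^2(m,k)=M\bar f(k),$$
and the conjugate formulas for $P_-$. Use these at the two ends of the word and simplify with (2). This gives (1), apart from the phase.

Including the framing correction, the phase is $\mathsf A^{2\nu_1m^2}(-\mathsf A^2)^{\nu_2m}$ for fixed integers $\nu_1,\nu_2$. For a knot and $M=2$, the sum is real and $J_2(K;-1)=\pm\det K\ne0$. Thus $\nu_1\equiv\nu_2\pmod2$. Since $g(m)=1$, the phase is $q^{(\nu_1-\nu_2)/2}$. ∎

## 3. The potential and its critical points

### 3.1. Notation

By a *form* we mean one of the following affine functions $\ell$ of $\xi\in\mathbb C^n$, each with a weight $w_\ell$:

- $\xi_j$, replaced by $1-\xi_j$ at a peak, with weight $2$ at hinges and $0$ otherwise;
- $\varepsilon_t(\xi_{t+1}-\xi_t)$ for $1\le t<n$, with weight $1$.

Let $\Omega=\{\xi:0<\operatorname{Re}\ell(\xi)<1\text{ for all forms }\ell\}$. Put $y=\operatorname{Im}\xi$ and $v_0=\operatorname{Vol}(K)/2\pi$. Define
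$$\mathcal L(s)=\frac{\operatorname{Li}_2(e(s))-\pi^2/6}{2\pi i},\qquad \mathcal Q(s)=\pi i(s^2-s)=-\mathcal L(s)-\mathcal L(1-s).$$
In $\log T$, replace $\log f,\log g,k_j,k_j^*$ by $\mathcal L,\mathcal Q,\xi_j,1-\xi_j$. This defines a holomorphic function on $\Omega$,
$$V=\sum_\ell\big(w_\ell\mathcal L(\ell)+w_\ell'\mathcal Q(\ell)\big),\qquad w'_\ell\in\mathbb Z.$$
With $X_j=e(\xi_j)$, $X_0=\infty$ and $X_{n+1}=0$, we have
$$2\pi iV=\sum_{t=0}^n\varepsilon_t\Big(\operatorname{Li}_2(X_{t+1}/X_t)-\operatorname{Li}_2(1/X_t)-\operatorname{Li}_2(X_{t+1})+\frac{\pi^2}6\Big).\tag{3}$$
This is Yokota's potential for the standard two-bridge diagram [Y, OT].

For $0\le t\le n$ put
$$p_t=\frac{1-1/X_t}{1-X_{t+1}/X_t},\qquad s_{t+1}=\frac{1-X_{t+1}}{1-X_{t+1}/X_t}.\tag{4}$$
Then $p_0=s_{n+1}=1$, and
$$E_j:=\exp\partial_jV=s_j^{\varepsilon_{j-1}}p_j^{-\varepsilon_j},\qquad X_j=\frac{s_{j+1}}{1-p_j}=\frac{1-s_j}{p_{j-1}}.\tag{5}$$
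We say that $E_j$ is *defined* if $X_j\notin\{1,X_{j-1},X_{j+1}\}$.

Let $D$ be the Bloch–Wigner dilogarithm, which is continuous on $\mathbb P^1(\mathbb C)$. Put $\mathcal D=\frac1{2\pi}\sum_\ell w_\ell D(e(\ell))$. Then $\operatorname{Re}V=\mathcal D+y\cdot\nabla_y\operatorname{Re}V$. The five-term relation, applied for each $t$, gives
$$2\pi\mathcal D=\sum_{t=0}^n\varepsilon_t\big(D(X_t)-D(X_{t+1})+D(X_{t+1}/X_t)\big)=\sum_{t=0}^n\varepsilon_t\big(D(p_t)+D(s_{t+1})\big).\tag{6}$$

### 3.2. Two results from hyperbolic geometry

Given $\alpha\in\mathbb R^n$, put $\alpha_0=\alpha_{n+1}=0$ and define $\alpha_j',\alpha_j''$ by $\alpha_j+\alpha_j'+\alpha_j''=\pi$ and
$$\alpha_j''-\alpha_j'=\varepsilon_{j-1}\Big(\alpha_{j-1}-\frac{\pi+\alpha_j}2\Big)+\varepsilon_j\Big(\alpha_{j+1}-\frac{\pi+\alpha_j}2\Big).\tag{7}$$

**Guéritaud–Futer** ([GF, Appendix]; also [P, Chapter 10]). The Sakuma–Weeks triangulation of $S^3\setminus K$ has $n$ layers of two tetrahedra. Give both tetrahedra in layer $j$ the angles $\alpha_j,\alpha_j',\alpha_j''$. Every edge then has angle sum $2\pi$, and primed angles occur in these sums with even coefficients. On the polytope where all angles are nonnegative, the total volume has a unique maximum. There all angles are positive, and they give the complete hyperbolic structure.

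The shapes $z_j^\circ$ of this structure, with $\arg z_j^\circ=\alpha_j$, satisfy
$$z_{j-1}^{\varepsilon_{j-1}}z_{j+1}^{\varepsilon_j}=(1-z_j^{\varepsilon_{j-1}})(1-z_j^{\varepsilon_j}),\qquad z_0=z_{n+1}=1.\tag{8}$$
Indeed, the argument of (8) is (7), and its modulus says that the $\alpha_j$-derivative of the volume vanishes. Conversely, (8) is the multiplicative form of (7) for the parameters $z$, $z'=1/(1-z)$, $z''=1-1/z$. By the evenness above, every solution of (8) in $(\mathbb C\setminus\{0,1\})^n$ satisfies the edge equations.

**Volume rigidity** (Francaviglia [F]). A solution of the edge equations of an ideal triangulation of a cusped hyperbolic manifold has algebraic volume at most the hyperbolic volume. Equality holds only for the complete solution. Thus solutions of (8) satisfy
$$2\sum_jD(z_j)\le\operatorname{Vol}(K),\quad\text{with equality only if }z=z^\circ.\tag{9}$$

### 3.3. The geometric saddle

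**Proposition 4.** *The function $V$ has a critical point $\xi^\circ\in\Omega$ at which $p_j^{\varepsilon_j}=s_j^{\varepsilon_{j-1}}=z_j^\circ$ and $\operatorname{Re}V=v_0$. The function $y\mapsto\operatorname{Re}V(\xi^\circ+iy)$ has positive definite Hessian on all of $\mathbb R^n$.*

*Proof.* Define $X^\circ$ by (5) from the stated values of $p_j,s_j$. The two expressions agree by (8). They show that $X_j^\circ$ has an argument $\theta_j\in(0,2\pi)$, given by
$$\theta_j=\begin{cases}\alpha_{j+1}+\alpha_j'&\varepsilon_j=+\\2\pi-\alpha_{j+1}-\alpha_j''&\varepsilon_j=-\end{cases}
\qquad\text{and}\qquad
\theta_j=\begin{cases}2\pi-\alpha_{j-1}-\alpha_j'&\varepsilon_{j-1}=+\\ \alpha_{j-1}+\alpha_j''&\varepsilon_{j-1}=-.\end{cases}$$
In particular $X_j^\circ\ne1$, and substitution in (4) returns the chosen $p_j,s_j$. Define $\xi^\circ$ by $e(\xi_j^\circ)=X_j^\circ$ and $2\pi\operatorname{Re}\xi_j^\circ=\theta_j$.

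*Difference forms.* Let $1\le t<n$ and $\varepsilon_t=+$. Then $\theta_{t+1}-\theta_t=\alpha_t''+\alpha_{t+1}''>0$. By (7),
$$2\alpha_t''\le\pi+\alpha_{t+1}-\alpha_t,\qquad 2\alpha_{t+1}''\le\pi+\alpha_t-\alpha_{t+1},$$
and each inequality is strict unless the index on its left is a hinge. For $\varepsilon_t=-$, use $\alpha'$ instead. So each difference form has real part in $(0,\frac12]$ at $\xi^\circ$, and $\frac12$ can occur only between two hinges.

*Hinge forms.* We use Markov triples, in the spirit of Bowditch [B]. Choose nonzero $A_j,B_j$ for $0\le j\le n+1$ such that
$$B_j/A_j=i(z_j^\circ)^{-1/2},\qquad B_{t+1}=B_t\ \text{ if }\varepsilon_t=+,\qquad A_{t+1}=A_t\ \text{ if }\varepsilon_t=-.$$
Thus $\arg(B_j/A_j)=(\pi-\alpha_j)/2\in(0,\pi/2]$. At step $t$, one member $C_{t+1}^-$ of the pair is replaced by a new member $C_t^+$. Put $C_0^-=C_{n+1}^+=0$. Comparing moduli by (8) and arguments by (7) gives $C_j^-C_j^+=A_j^2+B_j^2$. It follows that $X_j^\circ=-C_j^+/C_j^-$.

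For the three numbers involved in step $t$, the sum of the squares divided by the product equals $(C_j^-+C_j^+)/(A_jB_j)$ for both $j=t$ and $j=t+1$. This ratio is therefore constant, and it is nonzero at $j=0$. Rescale so that
$$C_j^-+C_j^+=A_jB_j.$$
Take a maximal interval $[j_1,j_2]$ on which $B_j=B$ is not replaced. Multiply the last equation by $\bar A_j$, sum over the interval, and take imaginary parts. The interior terms cancel, leaving
$$(\operatorname{Im}B)\sum_{j=j_1}^{j_2}|A_j|^2=\sum_{j\in\{j_1-1,\,j_2+1\}\cap[0,n+1]}\operatorname{Im}(B_j\bar A_j)>0.$$
The right-hand sum is nonempty because $\varepsilon$ is nonconstant. So $\operatorname{Im}B_j>0$ for all $j$, and likewise $\operatorname{Im}A_j<0$. Hence every $B_j$ lies in the open first quadrant and every $A_j$ in the open fourth quadrant.

At a valley, $X_j^\circ=-A_{j+1}/B_{j-1}$ lies in the upper half-plane. At a peak, $X_j^\circ=-B_{j+1}/A_{j-1}$ lies in the lower half-plane. So each hinge form has real part in $(0,\frac12)$.

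*Convexity.* The second vertical derivative of $\operatorname{Re}\mathcal L(s)$ is $2\pi\operatorname{Im}\frac{e(s)}{1-e(s)}$. It is positive for $0<\operatorname{Re}s<\frac12$ and zero for $\operatorname{Re}s=\frac12$. The linear parts of the forms that contribute positively span the dual of $\mathbb R^n$. This proves the Hessian claim.

*Criticality.* By (5), $\partial_jV(\xi^\circ)\in2\pi i\mathbb Z$. By (3), its imaginary part is
$$\big[\varepsilon_{j-1}\arg(1-X_j^\circ)-\varepsilon_j\arg(1-1/X_j^\circ)\big]+\big[\eta_j-\eta_{j-1}\big],$$
where $\eta_t=\varepsilon_t\arg(1-X_{t+1}^\circ/X_t^\circ)\in(-\pi,0]$. Each bracket has absolute value less than $\pi$. So $\partial_jV(\xi^\circ)=0$. Finally $\operatorname{Re}V(\xi^\circ)=\mathcal D(\xi^\circ)=v_0$ by (6). ∎

### 3.4. All other critical points have smaller volume

**Proposition 5.** *Consider a sequence of points $X\in(\mathbb C^*)^n$ such that, for each $j$, either $X_j\to1$, or $E_j$ is defined and $E_j\to1$. If $\liminf\mathcal D\ge v_0$, then $X\to X^\circ$.*

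*Proof.* After a small perturbation, all quantities in (4) and (5) are defined. It suffices to treat subsequences along which they all converge in $\mathbb P^1$.

Call $j$ *pinned* if $X_j\to1$. For unpinned $j$, put $z_j=p_j^{\varepsilon_j}$, so that $s_j^{\varepsilon_{j-1}}/z_j\to1$. The indices $0$ and $n+1$ count as unpinned, with $z_j=1$. Call $j$ *live* if it is unpinned and $z_j\not\to1$.

By (4), an unpinned neighbor of a pinned index has $z_j\to1$. If $t$ or $t+1$ is pinned, the $t$-th term of (6) tends to $0$. Therefore
$$2\pi\mathcal D=2\sum_{j\text{ live}}D(z_j)+o(1).$$
Let $I=[j_1,j_2]$ be a maximal interval of live indices. Then $z_{j_1-1},z_{j_2+1}\to1$. By (5), the equations (8) hold on $I$ up to factors $1+o(1)$. There are three cases.

*(a) Some $z_j$ with $j\in I$ tends to $0$ or $\infty$.* Divide the numbers $\log|z_j|$ by their largest absolute value on $I$, and pass to limits $\mu_j$. These are not all zero. They satisfy $\mu_{j_1-1}=\mu_{j_2+1}=0$ and
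$$\varepsilon_j\mu_{j+1}-(\varepsilon_j\mu_j)_+=(\varepsilon_{j-1}\mu_j)_+-\varepsilon_{j-1}\mu_{j-1}\qquad(j\in I),$$
where $r_+=\max(r,0)$. So the inequality $\varepsilon_j\mu_{j+1}>(\varepsilon_j\mu_j)_+$ propagates from each index to the next. It fails at $j_2$, and hence never holds.

Suppose $\mu_j=0$ for some $j\in I$. Then $\varepsilon_j\mu_{j+1}\le0$, and by symmetry $\varepsilon_{j-1}\mu_{j-1}\le0$. Their sum is zero, so both vanish. The recursion then makes every $\mu$ zero, a contradiction. Thus every $z_j$ with $j\in I$ tends to $0$ or $\infty$, and $I$ contributes no volume.

*(b) The limits are finite and nonzero, and the word $\varepsilon_I=(\varepsilon_{j_1-1},\dots,\varepsilon_{j_2})$ is constant.* Inverting the $z_j$ if necessary, the limits satisfy $z_{j-1}z_{j+1}=(1-z_j)^2$. The Chebyshev polynomials satisfy $U_k^2-1=U_{k-1}U_{k+1}$, so $z_{j_1-1+k}=U_k(w)^2$ for some $w$. The condition $z_{j_2+1}=1$ makes $w$ a zero of a Chebyshev polynomial. All the $z_j$ are then real, and $I$ contributes no volume.

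*(c) The limits are finite and nonzero, and $\varepsilon_I$ is nonconstant.* By (9), $I$ contributes at most $\operatorname{Vol}(K_{\varepsilon_I})$.

On each interval of type (c), let $\alpha_j$ be the geometric angles of $K_{\varepsilon_I}$. Put $\alpha_j=0$ elsewhere. At the latter indices, (7) gives $\alpha_j',\alpha_j''\ge0$, and the tetrahedra have volume zero. So $\alpha$ lies in the angle polytope of $K$, and its volume is $\sum_I\operatorname{Vol}(K_{\varepsilon_I})$, summed over intervals of type (c).

By hypothesis this sum is at least $\operatorname{Vol}(K)$. By Guéritaud–Futer, no $\alpha_j$ is zero. Hence $[1,n]$ is a single interval of type (c). Equality holds in (9), so $z\to z^\circ$, and $X\to X^\circ$ by (5). ∎

**Corollary 6.** *If $\mathcal D(\xi)\ge v_0$ and $\xi\notin\xi^\circ+\mathbb Z^n$, then either*

1. *$X_t=X_{t+1}\ne1$ for some $1\le t<n$, or*
2. *some $E_j$ is defined and differs from $1$.*

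*There are $R_0,\beta_0>0$ such that, when $\|y\|_\infty\ge R_0$, the second alternative can be strengthened to $|E_j-1|\ge\beta_0$.*

*Proof.* If the first alternative fails, $E_j$ is defined whenever $X_j\ne1$. Apply Proposition 5 to constant sequences and to sequences with $\|y\|_\infty\to\infty$. ∎

## 4. Modular factorization

Factorizations of the following kind are used in [BD, GZ]. Fix $\gamma$ and the class of $x$ modulo $\mathbb Z$; only finitely many classes occur. Put
$$\tau=cx+d,\quad\lambda=\tau/c,\quad\zeta=e(-a/c),\quad q=e(-\gamma x)=\zeta e^\hbar,\quad\tilde q=e(-x).$$
If $\tilde q$ has order $\tilde M$, then $q$ has order $M=\tau\tilde M$. Tildes denote the objects of Section 2 formed with $\tilde q$.

We use Faddeev's quantum dilogarithm in the normalization
$$\log\Psi(t)=\int_{\mathbb R+i0}\frac{e^{ts}}{(e^s-1)(e^{\tau s}-1)}\frac{ds}s\qquad(0<\operatorname{Re}t<1+\tau).$$
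The following properties are standard (see the appendix of [AK]). The function $\Psi$ is meromorphic, and holomorphic for $\operatorname{Re}t<1+\tau$. It satisfies
$$\Psi(t)=(1-e(t/\tau))\Psi(t+1)=(1-e(t))\Psi(t+\tau),\qquad \Psi(1)=\sqrt\tau\,e\Big(\frac18-\frac{\tau+\tau^{-1}}{24}\Big).$$
For fixed $o$, locally uniformly in $0<\operatorname{Re}w<1$,
$$\log\Psi(\tau w+o)\sim\sum_{m\ge0}\frac{B_m(o)}{m!}\Big(\frac{2\pi i}\tau\Big)^{m-1}\operatorname{Li}_{2-m}(e(w)),\tag{10}$$
where $B_m$ is the Bernoulli polynomial.

For fixed $0<o<1$ we also have, uniformly on bounded parts of the *closed* strip,
$$\log|\Psi(\tau w+o)|=\tau\operatorname{Re}\mathcal L(w)+O(\log\tau).\tag{11}$$
To see this, shift to the middle of the strip by the first functional equation. Then compare the sum of the terms $\log|1-e(t/\tau)|$ with its integral. These terms are monotone on each half of the strip, and their arguments $t$ stay a fixed distance from $\tau\mathbb Z$.

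Embed $\mathbb Z$ diagonally in $\mathbb C\times\mathbb Z/c$, and put $\varpi=(\tau,d)$, so that $\tilde M\varpi=M$. For $\kappa=(z,r)$ define
$$u(\kappa)=e\Big(\frac{z-r}c\Big),\qquad G(\kappa)=(-1)^re\Big(\frac{r-ar(r+1)}{2c}+\frac{z(z+1-\tau)}{2c\tau}\Big),$$
$$F(\kappa)=\frac{\varphi(\kappa)}{\varphi(0)},\qquad\varphi(\kappa)=\prod_{s=1}^c\Psi\Big(\frac{z+s}c+\tau\Big\{\frac{-a(r+s)}c\Big\}\Big).$$
The character $u$ has kernel $\mathbb Z$, and $u(\varpi)=\tilde q^{-1}$. The function $F$ is holomorphic for $\operatorname{Re}z<\tau$. Using $ad-bc=1$, direct substitution shows that $G$ is well defined and that
$$F(\kappa-1)=(1-\zeta^re^{\hbar z})F(\kappa),\qquad G(\kappa)=-\zeta^re^{\hbar z}G(\kappa-1),\tag{12}$$
$$F(\kappa)=(1-u(\kappa))F(\kappa+\varpi),\qquad G(\kappa+\varpi)=-u(\kappa)G(\kappa).\tag{13}$$
Consequently, for integers $p<\tilde M$ and $k<(p+1)\tau$,
$$f(k)=\tilde f(p)F(k-p\varpi),\qquad g(k)=\tilde g(p)G(k-p\varpi).$$
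For $p<0$, both sides of the first identity vanish.

Define $\mathcal T(\kappa_1,\dots,\kappa_n)$ from $T$ by replacing $f,g,k_j,k_j^*$ with $F,G,\kappa_j,\varpi-1-\kappa_j$. With $L_j=\lfloor k_j/\tau\rfloor$, we get $T(k)=\tilde T(L)\mathcal T(k-L\varpi)$. Thus
$$\sum_kT(k)=\sum_{0\le L_1,\dots,L_n<\tilde M}\tilde T(L)S_L,\tag{14}$$
where $S_L$ is the sum of $\mathcal T$ over the points with $0\le z_j<\tau$ and $u(\kappa_j)=\tilde q^{L_j}$. At these points $z_j\in\tilde M^{-1}\mathbb Z$.

Choose offsets $o_j\in(0,1/\tilde M)$ such that $\varepsilon_t(o_{t+1}-o_t)>0$ and $1,o_1,\dots,o_n$ are linearly independent over $\mathbb Q$. Put $\kappa_j=(\tau\xi_j-o_j,r_j)$ and $u_j=u(\kappa_j)$. The argument $\kappa_\ell$ corresponding to a form $\ell$ then has first coordinate $\tau\ell-o_\ell$, with $o_\ell\in(0,1)$ irrational. In particular, $\mathcal T$ is holomorphic where $0\le\operatorname{Re}\xi_j\le1$ for all $j$.

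Let $\Gamma$ be the counterclockwise square with vertices $0,\frac{1-i}2,1,\frac{1+i}2$. The residue theorem gives
$$S_L=\sum_{r\in(\mathbb Z/c)^n}\lambda^n\int_{\Gamma^n}\psi_L\mathcal T\,d\xi,\qquad\psi_L=\prod_j\frac1{\tilde q^{-L_j}u_j-1}.\tag{15}$$

## 5. Deforming the contour

Let $\Delta$ be a small closed ball about $\xi^\circ$ in $\xi^\circ+\mathbb R^n$. By Proposition 4 and the Cauchy–Riemann equations, $\operatorname{Re}V|_\Delta$ has a unique, nondegenerate maximum at $\xi^\circ$.

**Proposition 7.** *For each $L$ and $r$ there is $\delta>0$ such that*
$$\int_{\Gamma^n}\psi_L\mathcal T\,d\xi=\int_\Delta\mathcal T\,d\xi+O(e^{\lambda(v_0-\delta)}).$$

The proof occupies this section. All chains and rational functions in it are independent of $\lambda$. Fix
$$R>\max\big(R_0,\ 1+\|\operatorname{Im}\xi^\circ\|_\infty,\ 4\sup\mathcal D/\beta_0\big),\qquad\mathcal X=\{\xi:\|y\|_\infty\le R\}.$$
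Then $\mathcal X/\mathbb Z^n$ is compact.

### 5.1. Heights and admissible chains

Each $u_\ell=u(\kappa_\ell)$ is a root of unity times a Laurent monomial in the $u_j$. Let $\mathcal R$ be the ring obtained from $\mathbb C[u_1^{\pm1},\dots,u_n^{\pm1}]$ by inverting all $1-\omega u_\ell$, where $\omega$ is a root of unity. For a Laurent polynomial $P=\sum c_mu^m$ put
$$\operatorname{trop}_P(y)=\max_{c_m\ne0}(-2\pi m\cdot y).$$
Extend this to $\mathcal R$ by $\operatorname{trop}_{P/Q}=\operatorname{trop}_P-\operatorname{trop}_Q$.

Extend $h=\operatorname{Re}\mathcal L$ from $0\le\operatorname{Re}s\le1$ to $\mathbb C$ by
$$h(s)=h(s+1)+2\pi\max(0,-\operatorname{Im}s).$$
Then $h$ is continuous, and harmonic off the real axis. Its horizontal derivative is $-\log|1-e(s)|$. Define the *height* of $\psi\in\mathcal R$ by
$$H_\psi=\sum_\ell\big(w_\ell h(\ell)+w_\ell'\operatorname{Re}\mathcal Q(\ell)\big)+\operatorname{trop}_\psi(y).$$
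On $\Omega$ we have $H_1=\operatorname{Re}V$. Also $H_{\psi+\psi'}\le\max(H_\psi,H_{\psi'})$. Horizontal derivatives of $H_\psi$ do not depend on $\psi$. Since $\operatorname{trop}_\psi$ is homogeneous, the derivative along the radial field $y\cdot\nabla_y$ exists everywhere. We have
$$\frac{\partial H_\psi}{\partial\operatorname{Re}\xi_j}=\log|E_j|,\qquad y\cdot\nabla_yH_\psi=H_\psi-\mathcal D.\tag{16}$$

By (13), $F(\kappa_\ell)=b_p(u_\ell)F(\kappa_\ell-p\varpi)$ for $p\in\mathbb Z$, where $b_0=1$ and $b_p(u)=b_{p-1}(u)/(1-\tilde q^pu)$. Let $\Sigma_\ell(\psi)$ be the union of the intervals $[p,p+1]$ for which the reduced denominator of $\psi\,b_p(u_\ell)^{w_\ell}$ contains a factor $1-\omega u_\ell$. This set is empty, all of $\mathbb R$, or a half-line extending to the right.

Let $\rho_\ell(\xi)$ be the sum of $\operatorname{dist}(\xi_j,\mathbb Z)$ over the variables occurring in $\ell$. A compact set $\sigma\subset\mathcal X$ is *admissible for $\psi$* if, for some $\delta>0$,
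$$\operatorname{dist}\big(\ell(\xi),\Sigma_\ell(\psi)\big)\ge\delta\rho_\ell(\xi)\qquad\text{for all }\xi\in\sigma\text{ and all forms }\ell.\tag{17}$$

The torus $\Gamma^n$ is admissible for $\psi_L$. For one-variable forms this follows from the slopes of $\Gamma$. For a difference $\ell=\xi_j-\xi_k$, we have $\Sigma_\ell=[1,\infty)$ and $(1-\operatorname{Re}\xi_j)+\operatorname{Re}\xi_k\ge\rho_\ell/\sqrt2$.

**Lemma 8.** *If $\sigma$ is admissible for $\psi$, then $\psi\mathcal T$ is holomorphic near $\sigma$, and $\psi\mathcal T=O(\lambda^Ce^{\lambda H_\psi})$ on $\sigma$ for some $C$.*

*Proof.* At $\xi\in\sigma$, write each $F(\kappa_\ell)$ as $b_p(u_\ell)F(\kappa_\ell-p\varpi)$ with $p=\lfloor\operatorname{Re}\ell\rfloor$. The second factor is holomorphic there. It is $O(\lambda^Ce^{\lambda h(\ell-p)})$, by (11) and the distribution relation for $\operatorname{Li}_2$. The Gaussians and the numerator of the remaining rational function obviously have the required bounds.

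Suppose $1-\omega u_\ell$ remains in the denominator. Then (17) gives $|\operatorname{Im}\ell|\ge\delta|\ell-p'|$, where $p'$ is an integer nearest to $\ell$. Since $e(\lambda)$ is a fixed root of unity and $o_\ell$ is irrational,
$$\omega u_\ell=\vartheta\,e(\lambda(\ell-p'))$$
for a fixed $\vartheta\ne1$ of modulus one. On the cone $|\operatorname{Im}w|\ge\delta|w|$ we have $|1-\vartheta e(w)|\asymp\max(1,|e(w)|)$. This proves both claims. ∎

A *chain* is a finite sum $\sum\psi_\sigma\sigma$ of Lipschitz singular cubes, modulo degenerate cubes, with each $\sigma$ admissible for its coefficient $\psi_\sigma\in\mathcal R$. These form a chain complex. A chain is *negligible* if $H_{\psi_\sigma}<v_0$ on each of its cubes. A *cycle* is an $n$-chain with negligible boundary. Two cycles are *equivalent* if they differ by a boundary plus a negligible chain. Subdivision preserves equivalence classes.

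By Stokes' theorem and Lemma 8, the sums $\sum\int_\sigma\psi_\sigma\mathcal T\,d\xi$ for equivalent cycles differ by $O(e^{\lambda(v_0-\delta)})$. So we must show that $\psi_L\Gamma^n$ is equivalent to $\Delta$.

### 5.2. Modes

Let $\xi^1\in\mathcal X$. Let $J$ be a set of indices such that no form involving a variable $\xi_j$, $j\in J$, is integral at $\xi^1$. Let $U$ be a small ball about $\xi^1$. Put $b=\prod b_{p_\ell}(u_\ell)^{w_\ell}$, the product over these forms, with $p_\ell=\lfloor\operatorname{Re}\ell(\xi^1)\rfloor$.

Call $\psi$ *pure of mode $m\in\mathbb Z^J$* if $\psi b=u^m\psi'$, with $\psi'$ independent of the $u_j$, $j\in J$. We need three facts.

**(M1)** On $U$, the height of a pure coefficient is a smooth function plus a function independent of the $\xi_j$, $j\in J$. For $j\in J$,
$$\partial H_\psi/\partial y_j\equiv-\arg E_j\pmod{2\pi}.$$
This follows from $h(\ell)-\operatorname{trop}_{b_p}=h(\ell-p)$.

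**(M2)** The height of a sum of pure coefficients of distinct modes is the maximum of their heights. To see this, clear a common denominator.

**(M3)** An admissible term $\psi\sigma$ with $\sigma\subset U$ is a finite sum of admissible pure terms and a negligible term.

To prove (M3), consider a denominator factor $1-\omega u_\ell$ of $\psi b$, with $\ell$ involving $J$. Then $\operatorname{Im}\ell\ne0$ on $\sigma$. This is clear if $\ell(\xi^1)\notin\mathbb R$, and otherwise follows from (17), since $\rho_\ell>0$ on $U$. Expand the inverse of this factor geometrically in whichever of $u_\ell^{\pm1}$ is small on $\sigma$. Truncate so that the total remainder is negligible, and sort the terms by mode.

For forms not involving $J$, this does not enlarge $\Sigma_\ell$. For forms involving $J$, the set $\Sigma_\ell$ of a pure coefficient is at positive distance from $\ell(U)$. This proves (M3).

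### 5.3. Local descent

**Lemma 9.** *Each $\xi^1\in\mathcal X\setminus(\xi^\circ+\mathbb Z^n)$ has a ball $U$, a constant $\beta>0$, and smooth vector fields on $U$ as follows. There is either one field $W$ for all coefficients, or one field $W$ for each mode, bounded uniformly in the mode. They satisfy:*

1. *for any smooth $\chi\ge0$ compactly supported in $U$, the flow of $\chi W$ preserves $\mathcal X$ and, in finite time, sweeps admissible sets through admissible sets;*
2. *$H_\psi$ decreases along $W$ at rate at least $\beta$ wherever $H_\psi\ge v_0$.*

*The same holds on all integer translates of $U$, with the same constants.*

*Proof.* Let $\mathbf e_j$ be the coordinate vectors. By Corollary 6, one of the following cases applies.

*Case 1: $\mathcal D(\xi^1)<v_0$.* Take $W=-iy$. Descent follows from (16). In finite time, the flow decreases the left side of (17) by at most a bounded factor. It does not increase the right side.

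*Case 2: $X_t=X_{t+1}\ne1$.* Choose $t$ minimal. Then $\ell=\varepsilon_t(\xi_{t+1}-\xi_t)$ is the only form involving $\xi_t$ that is integral at $\xi^1$. Take $W=\varepsilon_t\mathbf e_t$, which moves $\ell$ to the left. The derivative of the height is $\log|1-e(\ell)|+O(1)$, which is at most $-1$ on a small ball.

For forms involving $\xi_t$, the function $\rho$ in (17) is bounded above and below on $U$. Moving $\ell$ to the left does not decrease its distance from $\Sigma_\ell$. For each other form involving $\xi_t$, the distance in (17) is either bounded below on $U$ or equal to the absolute value of its imaginary part. So admissibility is preserved.

*Case 3: $E_j$ is defined and $|E_j|\ne1$.* Take $W=\pm\mathbf e_j$, with the sign given by (16). Admissibility is checked as in Case 2.

*Case 4: $E_j$ is defined, $|E_j|=1$ and $E_j\ne1$.* Use modes with $J=\{j\}$. By (M1), for each mode $\partial H_\psi/\partial y_j$ has constant sign on $U$, and it is bounded away from zero uniformly in the mode.

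If $\xi^1$ is interior to $\mathcal X$, take $W=\pm i\mathbf e_j$ in the descending direction. If $\xi^1\in\partial\mathcal X$, Corollary 6 lets us assume $|\partial H_\psi/\partial y_j|\ge\beta_0/2$ on $U$. Take
$$W=\pm i\mathbf e_j-iy/R.$$
This field points weakly into $\mathcal X$. By (16), the derivative of the height is at most $-\beta_0/2+\sup\mathcal D/R<-\beta_0/4$ wherever $H_\psi\ge v_0$.

For pure coefficients, (17) is automatic for forms involving $\xi_j$. All other coordinates are fixed or scaled as in Case 1.

The last assertion follows from the periodicity of $E_j$ and $\mathcal D$. ∎

Choose a periodic cutoff $0\le\chi\le1$, supported in $U+\mathbb Z^n$ and equal to $1$ near $\xi^1$. A *move* consists of flowing a cycle along $\chi W$ for a time $s$. If $W$ depends on the mode, we first subdivide so that every cube meeting $\operatorname{supp}\chi$ lies in a translate of $U$. We then apply (M3) to those cubes and flow each mode separately.

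A move preserves the equivalence class. Indeed, negligible terms stay negligible by Lemma 9(2). By (M2), the boundary of each mode is negligible on faces meeting $\operatorname{supp}\chi$. The other faces sweep out degenerate cubes. So the swept $(n+1)$-chain gives the equivalence.

By (M2) and Lemma 9, each move has the following property, with $C$ independent of the cycle:

> **(∗)** Each point of the new cycle with height at least $v_0$ lies within $Cs$ of a point of the old cycle with at least the same height. The old height is larger by at least $\beta s$ if $\chi=1$ on the $Cs$-ball about the new point.

Suppose that the interiors of finitely many sets $\{\chi=1\}$ cover a compact subset of $\mathcal X/\mathbb Z^n$. A *round* consists of performing the corresponding moves in succession. Take $s$ so small that the total displacement is well below a Lebesgue number of the cover. Tracing backwards with (∗) shows that, over this compact set, any height at least $v_0$ after the round is at least $\beta s$ below the previous maximum height. Here $\beta s>0$ does not depend on the cycle.

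### 5.4. Reduction to the saddles

On $\Omega+\mu$, for $\mu\in\mathbb Z^n$, we may use modes with $J=\{1,\dots,n\}$. Their heights are exactly the functions
$$\operatorname{Re}V(\xi-\mu)-2\pi m\cdot y,\qquad m\in\mathbb Z^n.$$
Call the one with $m=0$ the *critical mode*. Choose a Morse ball $U_2\subset\Omega\cap\mathcal X$ for $\operatorname{Re}V$ about $\xi^\circ$, on which $|\nabla\operatorname{Re}V|<1$. On $U_2+\mu$, every noncritical mode descends at rate greater than $1$ along some constant field $\pm i\mathbf e_j$.

**Step 1.** *For every $\epsilon>0$, every cycle is equivalent to one of height less than $v_0+\epsilon$.*

Take a ball in $U_2$ about $\xi^\circ$ on which $\operatorname{Re}V<v_0+\epsilon$. On it and its translates, use the constant fields just described, and $W=0$ for the critical mode. This move satisfies (∗) at heights at least $v_0+\epsilon$. Together with Lemma 9, it gives a round covering all of $\mathcal X/\mathbb Z^n$. Finitely many repetitions suffice.

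**Step 2.** *Every cycle is equivalent to a finite sum of cycles of critical mode in the sets $U_2+\mu$.*

Choose balls $\xi^\circ\in U_0\Subset U_1\Subset U_2$. Fix a round covering the complement of $U_0+\mathbb Z^n$, with constant $\beta s$. Apply Step 1 with
$$\epsilon<\min\big(\beta s,\operatorname{dist}(U_1,\partial U_2)\big),$$
and then apply this round. Heights at least $v_0$ now occur only in $U_0+\mathbb Z^n$. After subdividing and discarding negligible cubes, the cycle lies in $U_1+\mathbb Z^n$.

Decompose it into modes. Each is a cycle by (M2). Translating a noncritical mode by $\epsilon$ along its descending field makes it negligible. This proves Step 2.

A cycle of critical mode is an ordinary relative cycle of the pair
$$\big(U_2,\ U_2\cap\{\operatorname{Re}V<v_0\}\big),$$
translated by $\mu$. By the Morse lemma, the $n$-th homology of this pair with complex coefficients is one-dimensional.

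### 5.5. The multiplicities

Let $\Pi_\mu=\xi^\circ+\mu+i\mathbb R^n$. Subdivide a chain until all cubes meeting $\Pi_\mu$ lie in $\Omega+\mu$. On each such cube, expand the coefficient in geometric series as in (M3), and extract the scalar coefficient of the critical mode. Only finitely many terms contribute to it. This operation is linear and commutes with restriction to faces. It therefore gives an ordinary chain in $(\mathbb C^n,\mathbb C^n\setminus\Pi_\mu)$, compatibly with boundaries.

By Proposition 4, the critical mode has height at least $v_0$ *everywhere* on $\Pi_\mu$. By (M2), its coefficient vanishes on every negligible cube meeting $\Pi_\mu$. So the intersection number with $\Pi_\mu$ defines an invariant $I_\mu$ of equivalence classes.

Orient $\Pi_\mu$ so that $I_0(\Delta)=1$. The translate of $\Delta$ in the critical mode has $I_\mu=1$, so it generates the local homology above. By Step 2, the numbers $I_\mu$ therefore determine the class of any cycle.

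The torus $\Gamma^n$ misses $\Pi_\mu$ for $\mu\ne0$. For $\mu=0$, the critical mode is the constant term. On the lower half of $\Gamma$, the expansion of $(\tilde q^{-L_j}u_j-1)^{-1}$ has no constant term. On the upper half, which runs from right to left, its constant term is $-1$. Hence $I_0(\psi_L\Gamma^n)=1$.

So $\psi_L\Gamma^n$ is equivalent to $\Delta$. This proves Proposition 7. ∎

## 6. Proof of the theorems

**The expansion.** The main term of Proposition 7 does not depend on $L$. Combining (1), for both $q$ and $\tilde q$, with (14) and (15), we get
$$\mathbf J_K(\gamma x)=(q/\tilde q)^\nu\tau^{\mathsf h+1}\Big(\mathbf J_K(x)\sum_r\lambda^n\int_\Delta\mathcal T\,d\xi+O(e^{\lambda(v_0-\delta)})\Big).\tag{18}$$
We may now set the offsets $o_j$ to zero. This translates $\Delta$ by a real vector of size $O(1/\tau)$, which affects only the error term.

Put $Y_j=\zeta^{r_j}e(\xi_j/c)$. The product $\mathcal T$ has $2\mathsf h+n-1$ factors $F$, each containing $\Psi(1)^{-1}$. By (10) and the distribution relation,
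$$\mathcal T\sim\tau^{-\mathsf h-(n-1)/2}e^{\lambda V(\xi)}a_r(\xi)\exp\sum_{m\ge1}R_m(Y)\hbar^m,\qquad a_r^{8c}=R_0(Y).$$
Here $a_r$ is holomorphic and nowhere zero on $\Omega$. The $R_m$ are rational functions over $\mathbb Q(\zeta)$, independent of $r$. The statement about $a_r^{8c}$ holds because the exponents $B_1(o)$ arising from (10) lie in $\frac1{2c}\mathbb Z$, and the remaining roots of unity have order dividing $8c$.

In the variables $2\pi i\xi_j$, the derivatives of $2\pi iV$ of order at least two are rational functions of $X$ over $\mathbb Q$. Also $\lambda V=2\pi iV/(c^2\hbar)$. Put $Y_j^\circ=e(\xi_j^\circ/c)$. Laplace's method gives
$$\lambda^n\int_\Delta\mathcal T\,d\xi\sim\tau^{1/2-\mathsf h}e^{\lambda V(\xi^\circ)}\,\frac{a_r(\xi^\circ)\,\Xi(\zeta^rY^\circ;\hbar)}{\sqrt{\det(-cV''(\xi^\circ)/2\pi)}},$$
where $\Xi\in1+\hbar\,\mathbb Q(\zeta)(Y)[[\hbar]]$ does not depend on $r$.

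Finally, $q/\tilde q=\zeta\,e(-d/c)\,e^\hbar e(\lambda)$. Thus (18) is the expansion in Theorem 1, with $\mathsf v=V(\xi^\circ)+2\pi i\nu$ and
$$\Phi_{a/c}(\hbar)=\frac{\big(\zeta\,e(-d/c)\,e^\hbar\big)^\nu}{\sqrt{\det(-cV''(\xi^\circ)/2\pi)}}\sum_{r\in(\mathbb Z/c)^n}a_r(\xi^\circ)\,\Xi(\zeta^rY^\circ;\hbar).\tag{19}$$
This depends only on $a/c$, since $a/c$ determines $d$ modulo $c$. For $c=1$ the sum has one term, so $\Phi_0(0)\ne0$.

**Arithmeticity.** By (4) and (5), $\mathbb Q(X^\circ)=\mathbb Q(z^\circ)$. The shapes of a geometric triangulation generate the invariant trace field [NR], so this field is $\mathbb F$. The $8c$-th power of the prefactor in (19) therefore lies in $\mathbb F(\zeta)[[\hbar]]$.

For $r\in\mathbb Z^n$, equation (12) shows that $\mathcal T(\kappa+r)/\mathcal T(\kappa)$ tends to a rational function $Z_r(Y)$ over $\mathbb Q(\zeta)$. These functions satisfy
$$Z_{r+s}(Y)=Z_s(Y)Z_r(\zeta^sY).$$
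Since $V'(\xi^\circ)=0$, we have $a_r(\xi^\circ)=a_0(\xi^\circ)Z_r(Y^\circ)$. Shifting the summation index shows that the $8c$-th power of the sum in (19) equals
$$R_0(Y)\Big(\sum_{0\le r_1,\dots,r_n<c}Z_r(Y)\,\Xi(\zeta^rY;\hbar)\Big)^{8c}$$
at *every* point $Y=\zeta^sY^\circ$. These points include all Galois conjugates of $Y^\circ$ over $\mathbb F(\zeta)$. Hence $\Phi_{a/c}^{8c}\in\mathbb F(\zeta)[[\hbar]]$.

**The exponent.** Proposition 4 gives $2\pi\operatorname{Re}\mathsf v=\operatorname{Vol}(K)$. For the imaginary part we use Yokota's formula ([Y]; [SY, Corollary 5.1]), with its orientation convention for $\operatorname{CS}$. For a reduced alternating diagram of a hyperbolic knot, it says that the equations $E_j=1$ have a geometric solution, at which
$$2\pi i\Big(V-\sum_j\xi_j\partial_jV\Big)\equiv i\big(\operatorname{Vol}(K)+i\operatorname{CS}(K)\big)\pmod{\pi^2}.$$
That solution has $\mathcal D=v_0$, so it is $X^\circ$ by Proposition 5. The correction term vanishes by Proposition 4. This completes the proof of Theorem 1.

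For Theorem 2, take $\gamma=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ and $x=N$, so that $\mathbf J_K(x)=1$. Sections 3–5 apply equally to links, and for them (18) holds up to a root of unity. In all cases
$$|\langle K\rangle_N|\sim C_K\,N^{3/2}\exp\big(N\operatorname{Vol}(K)/2\pi\big)$$
with $C_K>0$. ∎

## References

- [AK] J. E. Andersen, R. Kashaev, *A TQFT from quantum Teichmüller theory*, Comm. Math. Phys. 330 (2014).
- [B] B. Bowditch, *Markoff triples and quasifuchsian groups*, Proc. London Math. Soc. 77 (1998).
- [BD] S. Bettin, S. Drappeau, *Modularity and value distribution of quantum invariants of hyperbolic knots*, arXiv:1905.02045.
- [CZ] Q. Chen, S. Zhu, *On the asymptotic expansions of various quantum invariants II*, arXiv:2307.13670.
- [F] S. Francaviglia, *Hyperbolic volume of representations of fundamental groups of cusped 3-manifolds*, IMRN (2004).
- [GF] F. Guéritaud, with an appendix by D. Futer, *On canonical triangulations of once-punctured torus bundles and two-bridge link complements*, Geom. Topol. 10 (2006).
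- [GZ] S. Garoufalidis, D. Zagier, *Knots, perturbative series and quantum modularity*, arXiv:2111.06645.
- [H] M. Hajij, *The colored Kauffman skein relation and the head and tail of the colored Jones polynomial*, J. Knot Theory Ramifications 26 (2017).
- [K] R. Kashaev, *The hyperbolic volume of knots from the quantum dilogarithm*, Lett. Math. Phys. 39 (1997).
- [LO] J. Lovejoy, R. Osburn, *The colored Jones polynomial and Kontsevich–Zagier series for double twist knots*, arXiv:1710.04865.
- [M] J. Murakami, *Complexified tetrahedrons, fundamental groups, and volume conjecture for double twist knots*, arXiv:2501.00225.
- [MM] H. Murakami, J. Murakami, *The colored Jones polynomials and the simplicial volume of a knot*, Acta Math. 186 (2001).
- [NR] W. Neumann, A. Reid, *Arithmetic of hyperbolic manifolds*, in Topology '90, de Gruyter (1992).
- [O] T. Ohtsuki, *On the asymptotic expansions of the Kashaev invariant of hyperbolic knots with seven crossings*, Internat. J. Math. 28 (2017).
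- [OT] T. Ohtsuki, T. Takata, *On the Kashaev invariant and the twisted Reidemeister torsion of two-bridge knots*, Geom. Topol. 19 (2015).
- [P] J. Purcell, *Hyperbolic Knot Theory*, AMS (2020).
- [SY] M. Sakuma, Y. Yokota, *An application of non-positively curved cubings of alternating links*, arXiv:1612.06973.
- [Y] Y. Yokota, *On the complex volume of hyperbolic knots*, J. Knot Theory Ramifications 20 (2011).
- [Z] D. Zagier, *Quantum modular forms*, in Quanta of Maths, Clay Math. Proc. 11 (2010).
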